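# The Zero Range Limit of the Three-Body Problem in Dimension Three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine what happens to a three-particle Schrödinger operator in dimension three when the range of its resonant pair potentials tends to zero. For almost all masses, including equal masses, there is no limit. Instead the norm resolvent limit points (with any zero modes removed) form a torus of self-adjoint zero range Hamiltonians. For identical bosons this torus is the circle of Minlos–Faddeev Hamiltonians. The boundary condition at the triple collision comes from an index formula for the zero energy Faddeev operator on weighted spaces.

## 1 Introduction

This paper concerns three quantum particles in $\mathbb R^3$ interacting through local pair potentials of range $\varepsilon$, tuned so that the scattering lengths do not vanish as $\varepsilon\to0$. For two particles such operators converge to a point interaction [AGHH]. For three particles candidate limits were constructed by Minlos and Faddeev [MF]. Whether they are limits of Schrödinger operators is a question going back to Albeverio, Høegh-Krohn and Wu [AHW]. Our answer has three parts.

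- Every sequence $\varepsilon_n\to0$ has a subsequence along which the resolvents converge.
- Each limit is a self-adjoint zero range Hamiltonian, whose three-body boundary condition we identify.
- This condition is asymptotically quasi-periodic in $\log\varepsilon$, and the full family does not converge.

The statements are shortest for equal masses, so we give that case here and treat arbitrary masses in Section 4.

**Definition 1.1.** A real function $V$ on $\mathbb R^3$ is an *admissible potential* if $-\Delta+V\ge0$ and $|V(x)|\le C(1+|x|)^{-3-3\delta}$ for some $\delta\in(0,\frac12]$. It is *resonant* if $(-\Delta+V)u=0$ has a solution with $|x|u(x)\to1$ as $|x|\to\infty$.

For $a=1,2,3$ let $(x_a,y_a)$ be Jacobi coordinates on $\mathbb R^6$, with dual variables $P=(p_a,q_a)$ (see Section 1.1). Given admissible potentials $V_a$ and $\mu\in\mathbb R^3$, set
$$H_\varepsilon=-\Delta+\sum_a\frac{\varepsilon^{-2}}{1-\varepsilon\mu_a}V_a(x_a/\varepsilon),\qquad H=-\Delta+\sum_aV_a(x_a)$$
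on $L^2(\mathbb R^6)$. Let $\mathcal R$ be the set of $a$ for which $V_a$ is resonant. We always assume $\#\mathcal R\ge2$. For $a\in\mathcal R$ put $\alpha_a=\mu_a\|\nabla u_a\|^2/4\pi$; this is the inverse of the limiting scattering length.

A zero range Hamiltonian sends $\psi\in L^2$ to $F\in L^2$ when there is a *charge* $\xi=(\xi_a)_{a\in\mathcal R}\in L^2_{\rm loc}(\mathbb R^3)$ such that
$$|P|^2\hat\psi=\hat F+\sum_{a\in\mathcal R}\xi_a(q_a),\qquad\int_{|p_a|<r}\hat\psi\,dp_a=(4\pi r-2\pi^2\alpha_a)\xi_a(q_a)+o(1)\tag{1.1}$$
as $r\to\infty$, for $a\in\mathcal R$ and almost all $q_a$. These are the conditions of Skornyakov and Ter-Martirosyan [ST]. One must also restrict the behaviour of $\xi$ at infinity.

Suppose the masses are equal, all the $V_a$ equal one resonant potential $V$, and $\mu_1=\mu_2=\mu_3$. Let $s_0\approx1.006$ be the positive root of $8\sinh(\pi s/6)=\sqrt3\,s\cosh(\pi s/2)$. For $\theta\in\mathbb R/\pi\mathbb Z$ define $H^{\alpha,\theta}$ by (1.1) and Danilov's condition [Da], namely that for some $c\in\mathbb C$ and all $a$
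$$\int_{|q|>1}|q|^{3/2}\bigl|\xi_a(q)-c|q|^{-2}\sin(s_0\log|q|+\theta)\bigr|^2dq<\infty.$$
On bosonic functions these conditions describe the Minlos–Faddeev Hamiltonians. Let $\Pi_\varepsilon$ be the orthogonal projection onto $\operatorname{Ker}H_\varepsilon$ if $\mu=0$, and put $\Pi_\varepsilon=0$ otherwise.

**Theorem 1.2.** *There is $\theta_V\in\mathbb R/\pi\mathbb Z$, depending only on $V$, with the following property. If $\varepsilon_n\to0$ and $\theta_V+s_0\log\varepsilon_n\to\theta$ modulo $\pi$, then $H^{\alpha,\theta}$ is self-adjoint and*
$$\bigl\|(H_{\varepsilon_n}-z)^{-1}(1-\Pi_{\varepsilon_n})-(H^{\alpha,\theta}-z)^{-1}\bigr\|\to0\qquad(z\in\mathbb C\setminus\mathbb R).$$

The projection $\Pi_\varepsilon$ has finite rank and tends strongly to $0$. Thus $H_{\varepsilon_n}\to H^{\alpha,\theta}$ in the strong resolvent sense in every case, and the unitary groups converge strongly.

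**Theorem 1.3.** *The operators $H^{\alpha,\theta}$, $\theta\in\mathbb R/\pi\mathbb Z$, are distinct. Each is the limit of $H_\varepsilon$ along a geometric sequence of ratio $e^{-\pi/s_0}$, and $H_\varepsilon$ has no strong resolvent limit as $\varepsilon\to0$. If $V$ is even, this statement and Theorem 1.2 also hold on the bosonic subspace.*

Section 2 introduces the weighted spaces. Section 3 treats a dilation invariant model operator, its operator pencil on the sphere, and the zero range Hamiltonians. The general forms of Theorems 1.2 and 1.3 are Theorems 4.6 and 4.8. They cover all masses outside an explicit null set and all admissible potentials, with $\mu=0$ or $\mu$ outside a proper algebraic cone. We do not treat the remaining masses and values of $\mu$.

Two bodies of work bear on these results. The first concerns zero range limits. Convergence is known in dimension one [BCFT1, GHL] and dimension two [GH], where no three-body condition is needed. In dimension three the closest result we know is [BCFT2]. There a bosonic Hamiltonian, regularised by a three-body force so that it is bounded below, is obtained as a limit of non-local separable interactions. The unregularised Hamiltonians are analysed in [Mi], where their derivation from potentials is described as little developed; see also [De] for a different approach. Periodicity in $\log\varepsilon$ is known to physicists as a limit cycle [BHK], and its validity for general short range potentials is argued heuristically in [BH].

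The second is the theory of elliptic problems with conical or cylindrical ends [Ko, LM]. We follow the scheme of Elton [El]. A model operator is invertible for weights which avoid the spectrum of its pencil, and the full operator is then Fredholm. The index jumps by the multiplicities of the eigenvalues crossed, so self-adjointness determines it ([El], Theorems 1.4, 1.7 and 1.8). Our operator is an integral operator in momentum space, so we prove the versions we need. The use of Faddeev equations with a dilation invariant leading part comes from the work of Yafaev [Y] and Sobolev [So] on the Efimov effect. The compactness argument along a long cylinder is of a type standard in gluing problems.

### 1.1 Notation

Label each pair by the particle it omits, and let $m_a$ be the masses. After removing the centre of mass we give $\mathbb R^6$ the metric in which the kinetic energy is $-\Delta$. The coordinates $(x_a,y_a)$ are orthonormal, $x_a$ is a multiple of the relative position of pair $a$, and $q_a$ is a positive multiple of the momentum of particle $a$. For $\{a,b,c\}=\{1,2,3\}$ put
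$$c_{ab}=\sin\vartheta_{ab}=\Bigl(\frac{m_am_b}{(m_a+m_c)(m_b+m_c)}\Bigr)^{1/2},\qquad d_{ab}=\cos\vartheta_{ab},\qquad0<\vartheta_{ab}<\frac\pi2.$$
In the coordinates $(q,q')=(q_a,q_b)$ we have $dP=d_{ab}^{-3}dq\,dq'$, and $|P|^2$ equals
$$P_{ab}^2=d_{ab}^{-2}\bigl(|q|^2+|q'|^2+2c_{ab}\,q\cdot q'\bigr)\asymp|q|^2+|q'|^2 .$$

We fix $z\in\mathbb C\setminus\mathbb R$ and write $R_0(z)=(-\Delta-z)^{-1}$ and $k_z=(|q|^2-z)^{1/2}$, with $\operatorname{Re}k_z>0$. Put $c_0=(2\pi^2)^{-1/2}$, and let $\chi_r$ be the indicator function of $\{|q|\ge r\}$. Inner products are antilinear in the first entry. Constants implied by $\lesssim$ do not depend on $\varepsilon$ or on summation indices.

## 2 Function spaces

### 2.1 Weighted spaces of charges

For $j\in\mathbb Z$ let $\Sigma_j=\{e^{-j}\le|q|<e^{1-j}\}$. For $\mathbb C^{\mathcal R}$-valued functions set
$$|\xi|_j=e^{-j/2}\|\xi\|_{L^2(\Sigma_j)},\qquad|h|'_j=e^{j/2}\|h\|_{L^2(\Sigma_j)}.$$
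The spaces $Z_\beta$ and $Z'_\beta$ are normed by the $\ell^2$ norms of $e^{\beta j}|\xi|_j$ and $e^{\beta j}|h|'_j$ respectively. The dual of $Z_\beta$ is $Z'_{-\beta}$. The function $|q|^{s-2}$ has size $e^{-j\operatorname{Re}s}$ in $|\cdot|_j$, and is multiplied by $\varepsilon^s$ under the dilation $(D_\varepsilon\xi)(q)=\varepsilon^2\xi(\varepsilon q)$.

An operator has *block bound* $b_{jl}$ if its part from $\Sigma_l$ to $\Sigma_j$ has norm $\lesssim b_{jl}$ from $|\cdot|_l$ to $|\cdot|'_j$. By Young's inequality, the block bound $e^{-\kappa|j-l|}$ gives continuity $Z_\beta\to Z'_\beta$ for $|\beta|<\kappa$.

*Remark 2.1.* A kernel bounded by $(|q|+|q'|)^{-2}$ has Hilbert–Schmidt norm $\lesssim e^{-(j+l)/2-|j-l|}$ on $\Sigma_j\times\Sigma_l$. It therefore has block bound $e^{-|j-l|}$.

### 2.2 Weighted spaces of Faddeev amplitudes

Write $V_a=J_av_a^2$ with $v_a\ge0$ and $J_a(x)=\pm1$. Put $w_a(p)=(2\pi)^{-3/2}v_ae^{ip\cdot x}\in L^2(\mathbb R^3)$. For $\operatorname{Re}k\ge0$ let $A_a(k)$ be $J_a$ plus the compact operator with kernel $v_a(x)e^{-k|x-x'|}v_a(x')/4\pi|x-x'|$. Since $\int(1+|x|)^{2\delta}|V_a|<\infty$, direct estimates (in Hilbert–Schmidt norm for the operators) give
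$$\begin{gathered}\|w_a(p)-w_a(p')\|\lesssim|p-p'|^\delta,\qquad\|A_a(k)-A_a(k')\|\lesssim|k-k'|,\\A_a(k)=A_a(0)-\frac k{4\pi}v_a\langle v_a,\cdot\rangle+O(|k|^{1+\delta}).\end{gathered}\tag{2.1}$$

**Lemma 2.2.** *For each $k_0>0$ the inverse of $A_a(k)$ is bounded uniformly in $k\ge k_0$. If $a\notin\mathcal R$ then $A_a(0)$ is invertible. If $a\in\mathcal R$ its kernel is spanned by $\nu_a=-(4\pi)^{-1/2}J_av_au_a$, and*
$$\langle w_a(0),\nu_a\rangle=c_0,\qquad\langle\nu_a,(A_a(k)-\varepsilon\mu_aJ_a)\nu_a\rangle=\varepsilon\alpha_a-k+O(|k|^{1+\delta}).\tag{2.2}$$

*Proof.* The first statement holds because $-\Delta+V_a$ has no negative eigenvalue and $A_a(k)\to J_a$ as $k\to\infty$.

The kernel of $A_a(0)$ consists of the functions $J_av_au$ with $(-\Delta+V_a)u=0$ and $u=O(|x|^{-1})$. For these $\nabla u\in L^2$ and $4\pi|x|u\to-\int V_au$. A real solution minimises a non-negative form, hence so does its modulus, and by Harnack's inequality it has fixed sign. Thus the kernel has dimension at most one. Comparison near infinity with the subsolution $|x|^{-1}+|x|^{-3/2}$ shows that $\lim|x|u\ne0$ unless $u=0$.

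Finally $\int V_au_a=-4\pi$ and $\int V_au_a^2=-\|\nabla u_a\|^2$, which give (2.2). ∎

Put $\nu_a=0$ for $a\notin\mathcal R$. An *amplitude* is a function $\varphi=(\varphi_a)$ of $q\in\mathbb R^3$ with values in $L^2(\mathbb R^3)^3$. We write $\varphi=\xi\nu+\eta$, where $\xi$ is $\mathbb C^{\mathcal R}$-valued and $\eta_a=\varphi_a^\perp$ is orthogonal to $\nu_a$.

For small $\varepsilon>0$ define $L\in\mathbb N$ by $e^{-L}<\varepsilon\le e^{1-L}$. Divide $\mathbb R^3$ into the blocks
$$\Omega_0=\{|q|\ge1\},\qquad\Omega_j=\Sigma_j\quad(0<j<L),\qquad\Omega_L=\{|q|<e^{1-L}\}.$$
For $\varepsilon=0$ take $L=\infty$. Set
$$|\varphi|_j=e^{-j/2}\|\xi\|_{L^2(\Omega_j)}+\|\eta\|_{L^2(\Omega_j)},\qquad|g|'_j=e^{j/2}\|\langle\nu,g\rangle\|_{L^2(\Omega_j)}+\|g^\perp\|_{L^2(\Omega_j)},$$
where $\langle\nu,g\rangle=(\langle\nu_a,g_a\rangle)_{a\in\mathcal R}$. Norms $\|\cdot\|_\beta$, $\|\cdot\|'_\beta$ and block bounds are defined as before. For $\varepsilon=0$ we call the resulting spaces $\mathsf X_\beta$ and $\mathsf X'_\beta$. Again $\mathsf X_\beta^*=\mathsf X'_{-\beta}$.

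## 3 Model problems

### 3.1 The operator pencil

Define
$$T_z^\alpha=\alpha-k_z+K_z,\qquad(K_z\xi)_a(q)=\sum_{b\in\mathcal R\setminus\{a\}}\frac{c_0^2}{d_{ab}^3}\int\frac{\xi_b(q')\,dq'}{P_{ab}^2-z}.$$
The *model operator* $T=-|q|+K$ is obtained by putting $\alpha=0$ and $z=0$. It maps $Z_\beta\to Z'_\beta$ for $|\beta|<1$.

Let $Y$ be a $\mathbb C^{\mathcal R}$-valued spherical harmonic of degree $\ell$. For $|\operatorname{Re}s|<1$ the Funk–Hecke formula gives $T(|q|^{s-2}Y)=|q|^{s-1}\mathfrak B_\ell(s)Y$. The symmetric matrix $\mathfrak B_\ell(s)$ has diagonal entries $-1$ and off-diagonal entries
$$\lambda_\ell^{ab}(s)=\frac{(-1)^\ell}{\pi c_{ab}d_{ab}}\int_{\mathbb R}e^{st}Q_\ell\Bigl(\frac{\cosh t}{c_{ab}}\Bigr)dt,\qquad\lambda_0^{ab}(s)=\frac{\sin(s\vartheta_{ab})}{c_{ab}d_{ab}\,s\cos(\pi s/2)},$$
where $Q_\ell$ is the Legendre function of the second kind. The pencil of $T$ is $\mathfrak B=\bigoplus_\ell\mathfrak B_\ell$; it is even in $s$.

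For $w>1$, $Q_\ell(w)$ decreases to $0$ as $\ell\to\infty$, and $Q_1(w)\le1/(3(w^2-1))$. Hence $\mathfrak B_\ell$ is analytic in $|\operatorname{Re}s|<2$ for $\ell\ge1$, and $\mathfrak B_\ell(s)\to-1$ as $\ell+|\operatorname{Im}s|\to\infty$, uniformly in $|\operatorname{Re}s|\le1$.

The matrix $\mathfrak B_0$ has simple poles at $\pm1$. Each residue is a $2\times2$ or $3\times3$ matrix with zero diagonal, whose other entries are non-zero and of one sign. It is therefore invertible, and
$$\mathfrak B_0(s)^{-1}=O(|1-s|)\quad\text{as }s\to1.\tag{3.1}$$
It follows that $\mathfrak B$ has finitely many eigenvalues in $|\operatorname{Re}s|\le1$, each of finite algebraic multiplicity. Let $\Gamma$ be the set of real parts of those in the open strip.

**Definition 3.1.** The masses are *exceptional* if $\det\mathfrak B_\ell(\frac12)=0$ for some $\ell\ge0$, or $\det\mathfrak B_\ell(1)=0$ for some $\ell\ge1$.

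**Proposition 3.2.**

(i) *Every eigenvalue with $|\operatorname{Re}s|\le1$ is real or purely imaginary.*

(ii) *There is an eigenvalue $i\tau$ with $\tau\in\mathbb R\setminus\{0\}$. For each such eigenvalue and each non-zero $Y\in\operatorname{Ker}\mathfrak B(i\tau)$ we have $\tau\operatorname{Im}\langle Y,\mathfrak B'(i\tau)Y\rangle>0$.*

(iii) *The exceptional masses form a null set which does not contain equal masses. For equal masses and $\#\mathcal R=3$ the only eigenvalues with $|\operatorname{Re}s|\le1$ are $\pm is_0$, with kernel spanned by the constant $(1,1,1)$.*

*Proof.* We pass to Efimov's hyperspherical picture [Ef]. Take $Y$ of degree $\ell$ and $|\operatorname{Re}s|<2$, and put
$$f_a(y)=|y|^{s-1}Y_a,\qquad U_a=\frac1{\pi^2}\int\frac{f_a(y')\,dy'}{(|x_a|^2+|y_a-y'|^2)^2},\qquad U=\sum_{a\in\mathcal R}U_a.$$
Then $U$ is homogeneous of degree $s-2$ and harmonic off the planes $x_a=0$. The function $|x_a|U_a$ is the Poisson extension of $f_a$ at height $|x_a|$. So near $x_a=0$, $y_a\ne0$ there is a differentiable expansion
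$$U=\frac{f_a}{|x_a|}+U_a^0+O(|x_a|),\qquad U_a^0=-\sqrt{-\Delta}\,f_a+\sum_{b\ne a}U_b|_{x_a=0}.$$
For $|\operatorname{Re}s|<1$ the Fourier transform of $U^0$ is $T\hat f$, and $\hat f$ is a multiple of $|q|^{-s-2}Y$. Hence $U^0=\kappa_\ell(s)|y|^{s-2}\mathfrak B_\ell(s)Y$, where
$$\kappa_\ell(s)=2\,\frac{\Gamma(\frac{\ell+2+s}2)\Gamma(\frac{\ell+2-s}2)}{\Gamma(\frac{\ell+1+s}2)\Gamma(\frac{\ell+1-s}2)}$$
is the factor produced by $\sqrt{-\Delta}$ (here $\Gamma$ is Euler's function). By analyticity this persists for non-real $s$ with $|\operatorname{Re}s|=1$.

On $S^5$ we have $\Delta U=(4-s^2)U$ away from the disjoint spheres $x_a=0$. Apply Green's formula outside thin tubes around them, and shrink the tubes. This gives
$$\operatorname{Im}(s^2)\,\|U\|^2_{L^2(S^5)}=4\pi\operatorname{Im}\bigl(\kappa_\ell(s)\langle Y,\mathfrak B_\ell(s)Y\rangle\bigr),$$
which proves (i). Differentiating in $\operatorname{Re}s$ at $s=i\tau$ gives the inequality in (ii), since $\kappa_\ell(i\tau)>0$. Also $\lambda_0^{ab}(0)>1$, so $\mathfrak B_0(0)$ has a positive eigenvalue. As the Hermitian matrix $\mathfrak B_0(i\tau)$ tends to $-1$ at infinity, it is singular for some $\tau>0$.

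For equal masses $\mathfrak B_\ell$ has eigenvalues $-1+(\#\mathcal R-1)\lambda_\ell$ and $-1-\lambda_\ell$. If $\ell\ge1$ then $Q_\ell(2\cosh t)\le1/(9\cosh^2t)$, so $|\lambda_\ell|\le4/(9\sqrt3)<\frac12$ on the closed strip. On $(-1,1)$ we have $\lambda_0\ge\lambda_0(0)>1$. Thus each determinant in Definition 3.1 is a real analytic function of the masses which does not vanish at equal masses. Finally,
$$2\lambda_0(i\tau)=\frac{8\sinh(\pi\tau/6)}{\sqrt3\,\tau\cosh(\pi\tau/2)}$$
is positive, and is strictly decreasing for $\tau>0$ because $\coth t-1/t<\tanh t$. This gives (iii). ∎

### 3.2 Isomorphisms and the flux form

For $|\operatorname{Re}s|<1$ let $E(s)$ be the finite dimensional space of solutions of $T\zeta=0$ of the form $|q|^{s-2}\sum_m(\log|q|)^mY_m(q/|q|)$. Put
$$E_\sigma=\bigoplus_{\operatorname{Re}s=\sigma}E(s),\qquad E^\beta=\bigoplus_{|\sigma|<\beta}E_\sigma.$$

**Theorem 3.3.** *If $\beta\in(-1,1)\setminus\Gamma$ then $T:Z_\beta\to Z'_\beta$ has a bounded inverse $T_\beta^{-1}$. For two such weights $\beta<\beta'$, the difference $T_{\beta'}^{-1}-T_\beta^{-1}$ maps $Z'_\beta\cap Z'_{\beta'}$ continuously into $\bigoplus_{\beta<\sigma<\beta'}E_\sigma$.*

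*Proof.* The Mellin transforms $\int_0^\infty r^{1-s}\xi(r\,\cdot)\,dr$ and $\int_0^\infty r^{-s}h(r\,\cdot)\,dr$ identify $Z_\beta$ and $Z'_\beta$ with $L^2$ on the line $\operatorname{Re}s=\beta$. They turn $T$ into multiplication by $\mathfrak B(s)$, whose inverse is bounded on that line. For $h\in C_0^\infty(\mathbb R^3\setminus0)$ the difference of the two solutions is a sum of residues, each lying in some $E(s)$. Density completes the proof. ∎

If $|\xi|_j,|\xi'|_j\lesssim e^{\beta|j|}$ with $\beta<1$, the *flux*
$$\omega_r(\xi,\xi')=\langle\xi,[\chi_r,K]\xi'\rangle$$
is an absolutely convergent double integral (n.b. only points on opposite sides of $|q|=r$ contribute).

**Lemma 3.4.** *Let $\beta\in(0,1)\setminus\Gamma$. On $E^\beta$ the form $\omega=\omega_r$ is independent of $r$, invariant under $D_\varepsilon$, skew-Hermitian and non-degenerate. The spaces $E(s)$ and $E(s')$ are $\omega$-orthogonal unless $\bar s+s'=0$. If $\tau\in\mathbb R\setminus\{0\}$ and $0\ne\zeta\in E(i\tau)$ then $\omega(\zeta,\zeta)\ne0$.*

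*Proof.* Changing $r$ alters $\omega_r(\zeta,\zeta')$ by $\pm(\langle\chi\zeta,T\zeta'\rangle-\langle T\zeta,\chi\zeta'\rangle)=0$, where $\chi$ is the indicator function of an annulus. Dilation invariance follows, and it implies the orthogonality. The form is skew-Hermitian because $K$ is symmetric.

Given $\zeta\in E^\beta$ put $h=T\chi_1\zeta=-T(1-\chi_1)\zeta\in Z'_\beta\cap Z'_{-\beta}$. Then $\zeta=(T_\beta^{-1}-T_{-\beta}^{-1})h$ and $\omega(\zeta',\zeta)=-\langle\zeta',h\rangle$. Suppose this vanishes for all $\zeta'\in E^\beta$. Since $(T_\beta^{-1})^*=T_{-\beta}^{-1}$, every test function $h'$ satisfies
$$\langle h',\zeta\rangle=\langle(T_{-\beta}^{-1}-T_\beta^{-1})h',h\rangle=0.$$
Hence $\zeta=0$.

Proposition 3.2(ii) excludes Jordan chains of length two at $i\tau$. So $\zeta\in E(i\tau)$ has the form $|q|^{i\tau-2}Y$. In the variable $\log|q|$ the operator $K$ becomes convolution with an even kernel $\mathsf k$, and $\mathfrak B(s)=-1+\int\mathsf k(t)e^{st}dt$. Therefore
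$$\omega(\zeta,\zeta)=\int te^{-i\tau t}\langle Y,\mathsf k(t)Y\rangle\,dt=-\langle Y,\mathfrak B'(i\tau)Y\rangle\ne0.\qquad∎$$

A subspace of $E^\beta$ is *Lagrangian* if it equals its $\omega$-orthogonal complement.

### 3.3 Zero range Hamiltonians

Fix $\beta\in(0,1)\setminus\Gamma$, and assume that $\alpha=0$ or $\beta<\frac12$. Let
$$\mathcal W=\{\xi\in L^2_{\rm loc}(\mathbb R^3):\chi_1\xi\in Z_\beta\},\qquad\mathcal W'=\{h\in L^2_{\rm loc}(\mathbb R^3):\chi_1h\in Z'_{-\beta}\}.$$
These spaces are dual to each other. For a subspace $\Lambda\subseteq E^\beta$ let $\mathcal D(\Lambda)$ consist of those $\xi\in L^2_{\rm loc}$ with $\chi_1(\xi-\zeta)\in Z_{-\beta}$ for some $\zeta\in\Lambda$. We call $\zeta$, which is unique, the *asymptotic part* of $\xi$. All three spaces carry their natural norms.

Elements of $E^\beta$ have size $O(e^{\beta_1|j|})$ for some $\beta_1<\beta$. So for $\xi,\xi'\in\mathcal D(E^\beta)+E^\beta$ with asymptotic parts $\zeta,\zeta'$, Remark 2.1 gives
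$$\omega_r(\xi,\xi')=\omega(\zeta,\zeta')+O(r^{\beta_1-\beta})\quad\text{as }r\to\infty.\tag{3.2}$$

**Definition 3.5.** $H^{\alpha,\Lambda}$ is the operator $\psi\mapsto F$ given by (1.1) with $\xi\in\mathcal D(\Lambda)$.

It is single valued, since the second part of (1.1) determines $\xi$ from $\psi$. Define $G_z$ by
$$\widehat{G_z\xi}=\frac{c_0}{|P|^2-z}\sum_{a\in\mathcal R}\xi_a(q_a),\qquad\text{so that}\qquad(G_{\bar z}^*f)_a=c_0\int\frac{\hat f\,dp_a}{|P|^2-z}.$$
We have $\|G_z\xi\|^2\lesssim\int|\xi|^2(1+|q|)^{-1}$, so $G_z:\mathcal W\to L^2$ is bounded. It is injective: if $\sum_b\xi_b(q_b)=0$, average over $|p_a|<r$ and let $r\to\infty$ to get $\xi_a=0$. Hence $G_{\bar z}^*:L^2\to\mathcal W'$ has dense range.

Now $\int_{|p|<r}(|p|^2+k^2)^{-1}dp=4\pi r-2\pi^2k+o(1)$. Writing $-c_0\xi$ for the charge in (1.1), we find that $(H^{\alpha,\Lambda}-z)\psi=f$ is equivalent to
$$\psi=R_0(z)f-G_z\xi,\qquad T_z^\alpha\xi=G_{\bar z}^*f,\qquad\xi\in\mathcal D(\Lambda).\tag{3.3}$$

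**Lemma 3.6.**

(i) *If $\xi\in\mathcal W$ and $T_z^\alpha\xi\in\mathcal W'$ then $\xi\in\mathcal D(E^\beta)$ and $\|\xi\|_{\mathcal D}\lesssim\|T_z^\alpha\xi\|_{\mathcal W'}+\|\xi\|_{\mathcal W}$.*

(ii) *If $\Lambda$ is Lagrangian then $T_z^\alpha:\mathcal D(\Lambda)\to\mathcal W'$ is continuous and injective, with closed range.*

*Proof.* For $|q|\ge1$ we have $k_z-|q|=O(|q|^{-1})$, and the kernel of $K_z-K$ is $O((|q|+|q'|)^{-4})$. Let $\|\xi\|_{\mathcal W}\le1$ and $h=T\chi_1\xi-\chi_1T_z^\alpha\xi$. Remark 2.1 gives
$$|h|'_j\lesssim e^{-j},\qquad|h|'_{-j}\lesssim e^{-j}+|\alpha|e^{(\beta-1)j}\qquad(j\ge0).$$
Our assumption on $\alpha$ and $\beta$ makes $h$ bounded in $Z'_\beta\cap Z'_{-\beta}$. Theorem 3.3 now gives (i). The same bound gives the continuity in (ii).

Suppose $T_z^\alpha\xi=0$ with $\xi\in\mathcal D(\Lambda)$, and put $\xi_r=(1-\chi_r)\xi$. Then
$$0=\operatorname{Im}\langle\xi_r,T_z^\alpha\xi\rangle=\operatorname{Im}z\,\|G_z\xi_r\|^2+\operatorname{Im}\langle\xi_r,K_z\chi_r\xi\rangle.$$
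The last term is $\frac i2\omega_r(\xi,\xi)+O(r^{2\beta-2})$, which tends to $0$ by (3.2). So $G_z\xi=0$, and $\xi=0$.

Finally suppose $\|\xi_n\|_{\mathcal D}=1$ and $T_z^\alpha\xi_n\to0$. The function $\alpha-k_z$ is bounded away from $0$, and $K_z:\mathcal W\to L^2(|q|<r)$ is compact. So a subsequence converges in $L^2_{\rm loc}$, hence in $\mathcal W$, and hence in $\mathcal D(\Lambda)$ by (i). Its limit contradicts injectivity. ∎

## 4 Main results

### 4.1 The Faddeev operator and general estimates

Suppose $(H_\varepsilon-z)\psi=f$. Put $\Psi=\varepsilon^2\psi(\varepsilon\,\cdot)$ and $F=\varepsilon^4f(\varepsilon\,\cdot)$, so that $\|F\|=\varepsilon\|f\|$. Define amplitudes $\varphi=\varphi(\psi)$ and $g$ as the Fourier transforms in $y_a$ of
$$(1-\varepsilon\mu_a)^{-1}J_av_a\Psi\qquad\text{and}\qquad v_aR_0(\varepsilon^2z)F.$$
The Schrödinger equation then gives
$$\hat\psi=\frac1{|P|^2-z}\Bigl(\hat f-\sum_a\varepsilon^2\langle w_a(\varepsilon p_a),\varphi_a(\varepsilon q_a)\rangle\Bigr)\qquad\text{and}\qquad\mathcal A_\varepsilon\varphi=g.\tag{4.1}$$
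Here $\mathcal A_\varepsilon=M_\varepsilon+X_\varepsilon$, and $M_\varepsilon$ multiplies $\varphi_a(q)$ by $A_a(k_{\varepsilon^2z})-\varepsilon\mu_aJ_a$. The operator $X_\varepsilon$ has zero diagonal and entries $v_aR_0(\varepsilon^2z)v_b$, with kernels
$$\frac{w_a(p_a)\langle w_b(p_b),\cdot\rangle}{d_{ab}^3\,(P_{ab}^2-\varepsilon^2z)},$$
where $p_a$ and $p_b$ are linear functions of $(q,q')$. These formulae also define a formally self-adjoint operator $\mathcal A_0$. The Cauchy–Schwarz inequality in $p_a$ gives
$$\|g\|_{L^2(\Omega_j)}\lesssim\varepsilon e^{j/2}\|f\|,\qquad|g|'_j\lesssim e^{j-L}\|f\|.\tag{4.2}$$

**Lemma 4.1.**

(i) *The blocks of $X_\varepsilon$ are compact, with bound $e^{-|j-l|}$. There is an extra factor $e^{-l/2}$ for the part acting on $\eta$, and an extra factor $e^{-j/2}$ for the $\perp$ component of the image.*

(ii) *In the blocks for $\varepsilon=0$, the rows $j<L$ of $\mathcal A_\varepsilon-\mathcal A_0+\varepsilon\mu J$ have bound $\varepsilon^2e^{2\min(j,l)-|j-l|}$. The operator $\varepsilon\mu J$ has bound $|\mu|\varepsilon e^j\delta_{jl}$.*

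(iii) *For $j\ge1$,*
$$\|\eta\|_{L^2(\Omega_j)}\lesssim\|(\mathcal A_\varepsilon\varphi)^\perp\|_{L^2(\Omega_j)}+e^{-j/2}\sum_le^{-|j-l|}|\varphi|_l.$$

*Proof.* The kernel of $X_\varepsilon$ is $O((|q|+|q'|+\varepsilon)^{-2})$. So the Hilbert–Schmidt bound of Remark 2.1 holds on $\Omega_j\times\Omega_l$ unless $j=l=0$. For that block, note that functions of $q_a$ commute with $v_a$. Hence $\chi_rX_\varepsilon$ and $X_\varepsilon\chi_r$ have $L^2$ norm $O(r^{-2})$, and the block is a norm limit of Hilbert–Schmidt operators. This proves (i).

Part (ii) follows in the same way from the resolvent identity and (2.1). For (iii) use (i), the invertibility of $A_a(0)$ on $\nu_a^\perp$, and the bound $M_\varepsilon-A(0)=O(e^{-j})$ on $\Omega_j$. ∎

Let $\mathcal A^\flat$ send $\xi\nu+\eta$ to the amplitude $g$ with $\langle\nu,g\rangle=T\xi$ and $g^\perp=A(0)\eta$. Let $\chi$ be the indicator function of $\bigcup_{0<j<L}\Omega_j$.

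**Proposition 4.2.** *Let $0<\gamma\le\delta$ and $|\beta|+\gamma<1$. Let $\rho$ equal $\rho_j=e^{-\gamma j}+e^{-\gamma(L-j)}$ on $\Omega_j$. Then, uniformly in small $\varepsilon\ge0$,*
$$\|(\mathcal A^\flat\chi-\chi\mathcal A_\varepsilon)\varphi\|'_\beta\lesssim\|\rho\varphi\|_\beta,\tag{4.3}$$
*where the left side is computed over all the annuli $\Sigma_j$. If $\beta\notin\Gamma$ then also*
$$\|\varphi\|_\beta\lesssim\|\mathcal A_\varepsilon\varphi\|'_\beta+\|\rho\varphi\|_\beta\tag{4.4}$$
*whenever the left side is finite.*

*Proof.* The operator in (4.3) has block bound
$$e^{-|j-l|}\min\bigl(1,\;e^{-\delta\min(j,l)}+e^{-\delta(L-\max(j,l))}\bigr).$$
For $0<j,l<L$ this follows from (2.1), (2.2) and Lemma 4.1. For other $j,l$ the minimum is $1$, and Remark 2.1 and Lemma 4.1(i) suffice. The displayed bound is at most a constant times $e^{-(1-\gamma)|j-l|}\rho_l$, which gives (4.3).

Theorem 3.3 gives $\|\chi\varphi\|_\beta\lesssim\|\mathcal A^\flat\chi\varphi\|'_\beta$. Since $\rho\ge1$ where $\chi=0$, (4.4) follows. ∎

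### 4.2 The index at zero energy

Let $N_\beta$ be the kernel of $\mathcal A_0:\mathsf X_\beta\to\mathsf X'_\beta$.

Given $\sigma\in(-1,1)$, take $\sigma_-<\sigma<\sigma_+$ sufficiently close to $\sigma$. Apply (4.3) with $\varepsilon=0$, $\beta=\sigma_+$ and $\gamma=\sigma_+-\sigma_-$. Together with Theorem 3.3 it gives
$$\{\varphi\in\mathsf X_{\sigma_-}:\mathcal A_0\varphi\in\mathsf X'_{\sigma_+}\}=\mathsf X_{\sigma_+}\oplus(1-\chi_1)E_\sigma\nu.\tag{4.5}$$
For the inclusion $\supseteq$ we use $T(1-\chi_1)\zeta=-T\chi_1\zeta\in Z'_{\sigma_+}$.

Thus each $\Phi\in N_{\sigma_-}$ has a *leading term* $\zeta\in E_\sigma$. The leading terms form a subspace $\Lambda_\sigma\cong N_{\sigma_-}/N_{\sigma_+}$. In particular $N_\beta$ is constant on the components of $(-1,1)\setminus\Gamma$.

**Theorem 4.3.** *Let $\beta\in(-1,1)\setminus\Gamma$. Then $\mathcal A_0:\mathsf X_\beta\to\mathsf X'_\beta$ is Fredholm. If $\beta>0$, then $\Lambda^\beta=\bigoplus_{|\sigma|<\beta}\Lambda_\sigma$ is a Lagrangian subspace of $E^\beta$.*

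*Proof.* Suppose $\|\varphi_n\|_\beta=1$ and $\mathcal A_0\varphi_n\to0$. On each block $M_0$ is invertible, and each row of $X_0$ is compact. So a subsequence converges on each block. Then $\rho\varphi_n$ converges in $\mathsf X_\beta$, and so does $\varphi_n$ by (4.4). Hence the kernel is finite dimensional and the range is closed.

The adjoint map is $\mathcal A_0$ with weight $-\beta$. Therefore $\mathcal A_0$ is Fredholm, with index
$$i(\beta)=\dim N_\beta-\dim N_{-\beta}.$$

Since $\mathsf X'_{\sigma_+}$ is dense in $\mathsf X'_{\sigma_-}$, it maps onto the cokernel for the weight $\sigma_-$. So $\mathcal A_0$ has index $i(\sigma_-)$ as a map from the space (4.5) to $\mathsf X'_{\sigma_+}$. Thus $i(\sigma_-)=i(\sigma_+)+\dim E_\sigma$. Summing over $|\sigma|<\beta$ and using $i(-\beta)=-i(\beta)$, we obtain
$$\dim\Lambda^\beta=\dim N_{-\beta}-\dim N_\beta=\tfrac12\dim E^\beta.$$

By Lemma 3.4 it remains to show that $\omega(\zeta,\zeta')=0$ when $\zeta\in\Lambda_\sigma$ and $\zeta'\in\Lambda_{-\sigma}$. Let $\Phi,\Phi'$ be solutions with these leading terms. Then
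$$\langle\Phi,[\chi_r,X_0]\Phi'\rangle=\langle\chi_r\Phi,\mathcal A_0\Phi'\rangle-\langle\mathcal A_0\Phi,\chi_r\Phi'\rangle=0.$$
Replace $\Phi$, $\Phi'$ and $X_0$ by $\zeta$, $\zeta'$ and $K$. By (4.5), (2.1) and Lemma 4.1(i), the error from the $(j,l)$ block is at most $e^{-|j-l|-\sigma(j-l)-\gamma\min(j,l)}$ times a polynomial in $|j|$ and $|l|$, for some small $\gamma>0$. Only blocks on opposite sides of $|q|=r$ contribute, so the total error tends to $0$ as $r\to0$. Hence $\omega(\zeta,\zeta')=0$. ∎

The next two results deal with the solutions which decay too quickly to contribute to $\Lambda^\beta$.

**Proposition 4.4.** *Suppose the masses are not exceptional, $\beta>0$ and $[\beta,1)\cap\Gamma=\emptyset$. Then each $\Phi\in N_\beta$ satisfies $|\Phi|_j\lesssim e^{-j}$, and is the amplitude $(J_av_a\Psi)_a$ of some $\Psi\in\operatorname{Ker}H$ depending linearly on $\Phi$.*

*Proof.* We may increase $\beta$ so that $\beta+\delta>1$. Write $\Phi=\xi\nu+\eta$ and $h=T(1-\chi_1)\xi$. By (2.1) and (2.2), on $|q|<1$ we have $h=-I$ up to an error of size $e^{-(\beta+\delta)j}$ in $|\cdot|'_j$. Here
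$$I_a(q)=\langle\nu_a,(X_0\Phi)_a\rangle-(K(1-\chi_1)\xi)_a=\sum_{b\ne a}\int\frac{t_{ab}(q,q')}{P_{ab}^2}\,dq'.$$
The numerators satisfy $|t_{ab}(q,q')-t_{ab}(0,q')|\lesssim|q|^\delta\|\Phi(q')\|$. For $|q'|<1$ they also satisfy $|t_{ab}|\lesssim(|q|+|q'|)^\delta|\xi(q')|+\|\eta(q')\|$.

*Claim: $I(q)=I(0)+O(|q|^{\beta+\delta-1})$.* On an annulus $|q'|\asymp r'<1$ the integrals of $|\xi|$ and $\|\eta\|$ are $O(r'^{1+\beta})$ and $O(r'^{1+\beta+\delta})$ respectively. So the annuli with $r'\le|q|$ contribute $O(|q|^{\beta+\delta-1})$ to each of $I(q)$ and $I(0)$. An annulus with $|q|<r'<1$ contributes $O(|q|^\delta r'^{\beta-1})$ to their difference, and the region $|q'|\ge1$ contributes $O(|q|^\delta)$. Summation proves the claim.

Thus $h=-(1-\chi_1)I(0)+h'$ with $h'\in Z'_\beta\cap Z'_1$. The Mellin transform of the first term is $-I(0)/(1-s)$, which is constant on the sphere. Its pole is therefore cancelled by (3.1). Moreover $\mathfrak B(s)^{-1}$ is bounded on $\beta\le\operatorname{Re}s<1$, by Proposition 3.2(i) and the assumption on the masses.

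Hence $(1-\chi_1)\xi$ is bounded in $Z_{\beta'}$ as $\beta'\uparrow1$, and so lies in $Z_1$. Lemma 4.1(iii) then gives $|\Phi|_j\lesssim e^{-j}$ and $\int\|\Phi\|^2(1+|q|^{-1})\,dq<\infty$. It follows that
$$\hat\Psi=-|P|^{-2}\sum_a\langle w_a(p_a),\Phi_a(q_a)\rangle\tag{4.6}$$
defines a function $\Psi\in H^2(\mathbb R^6)$. The equation $\mathcal A_0\Phi=0$ says that $\Phi_a=J_av_a\Psi$, and then (4.6) says that $H\Psi=0$. ∎

Now let $0<\beta<\frac12$ with $[\beta,1-\beta]\cap\Gamma=\emptyset$. Then $N_\beta=N_{\beta'}\subset L^2$ for some $\beta'\in(1-\beta,1)$. On this space define
$$\mathfrak q_\mu(\Phi',\Phi)=\sum_a\mu_a\langle\Phi'_a,J_a\Phi_a\rangle.$$
Let $\mathcal C$ be the set of $\mu$ for which $\mathfrak q_\mu$ is degenerate (n.b. $\mathcal C$ is empty if $N_\beta=0$).

**Lemma 4.5.** *$\mathcal C$ is the zero set of a homogeneous polynomial which does not vanish at $(1,1,1)$.*

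*Proof.* The polynomial is $\det\mathfrak q_\mu$. Pairing $\mathcal A_0\Phi=0$ with $\Phi$ gives $\mathfrak q_{(1,1,1)}(\Phi,\Phi)=-\||P|\hat\Psi\|^2$, with $\hat\Psi$ as in (4.6). If this vanishes, then $\mathcal A_0\Phi=0$ reduces to $J\Phi=0$. So the form is negative definite. ∎

### 4.3 Convergence of the resolvents

**Theorem 4.6.** *Suppose the masses are not exceptional and one of the following holds.*

(a) *$\mu=0$. Choose $\beta\in(0,1)$ with $[\beta,1)\cap\Gamma=\emptyset$, and let $\Pi_\varepsilon$ be the orthogonal projection onto $\operatorname{Ker}H_\varepsilon$.*

(b) *$\mu\notin\mathcal C$. Choose $\beta\in(0,\frac12)$ with $[\beta,1-\beta]\cap\Gamma=\emptyset$, and put $\Pi_\varepsilon=0$.*

*Then $\Pi_\varepsilon$ has finite rank and tends strongly to $0$. If $\varepsilon_n\to0$ and $D_{\varepsilon_n}\Lambda^\beta\to\Lambda$ in the Grassmannian of $E^\beta$, then $H^{\alpha,\Lambda}$ is self-adjoint and*
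$$\bigl\|(H_{\varepsilon_n}-z)^{-1}(1-\Pi_{\varepsilon_n})-(H^{\alpha,\Lambda}-z)^{-1}\bigr\|\to0\qquad(z\in\mathbb C\setminus\mathbb R).$$

Suitable $\beta$ exist because $\Gamma$ is finite and, by Proposition 3.2(i), does not contain $\frac12$. The Grassmannian is compact, so the theorem applies to a subsequence of any sequence $\varepsilon_n\to0$. The limit $\Lambda$ is Lagrangian by Lemma 3.4 and Theorem 4.3.

For the proof we write $\varepsilon=\varepsilon_n$ and introduce the bounded operator
$$S_z=R_0(z)-G_z(\alpha-k_z)^{-1}G_{\bar z}^*=S_{\bar z}^*.$$
The next lemma describes a bounded sequence of solutions at the two ends $|q|\asymp1$ and $|q|\asymp\varepsilon$.

**Lemma 4.7.** *Suppose $(H_\varepsilon-z)\psi_n=f_n$ and $f_n\to f$ weakly. Suppose also that $\varphi_n=\varphi(\psi_n)=\xi_n\nu+\eta_n$ satisfies $\varepsilon^\beta\|\varphi_n\|_\beta\lesssim1$. Put $\tilde\xi_n=D_\varepsilon(1-\chi_1)\xi_n$. Then the following hold along a subsequence.*

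(i) *On each fixed block, $\varepsilon^\beta\varphi_n$ converges in $L^2$ to some $\Phi\in N_\beta$. In case (b), $\Phi=0$.*

(ii) *$\|\eta_n\|_{L^2(\Omega_{L-i})}\to0$ for each $i$. Also $\tilde\xi_n-(\alpha-k_z)^{-1}G_{\bar z}^*(f_n-f)\to\xi$ in $L^2_{\rm loc}$, where $\xi\in\mathcal D(\Lambda)$ and $T_z^\alpha\xi=G_{\bar z}^*f$.*

(iii) *$\psi_n-S_z(f_n-f)\to R_0(z)f-G_z\xi$ in $L^2$.*

*Proof.* We have $|\varphi_n|_j\lesssim e^{\beta(L-j)}$ for $j\le L$. In the blocks for $\varepsilon=0$ we also have $|\varphi_n|_j\lesssim1$ for $j\ge L$. For any $\Phi'\in N_{-\beta}$ and $r\ge e^{1-L}$, symmetry of $\mathcal A_0$ gives
$$\langle\chi_r\Phi',g_n\rangle=\langle\chi_r\Phi',(\mathcal A_\varepsilon-\mathcal A_0)\varphi_n\rangle+\langle\Phi',[\chi_r,X_0]\varphi_n\rangle.\tag{4.7}$$

*Part (i).* Pass to a subsequence along which $\varepsilon^\beta\varphi_n\to\Phi\in\mathsf X_\beta$ weakly on each block. On a fixed block $\varepsilon^\beta g_n\to0$ and $M_\varepsilon^{-1}\to M_0^{-1}$ in norm. Lemma 4.1 shows that $\varepsilon^\beta X_\varepsilon\varphi_n\to X_0\Phi$ strongly there. So the convergence is strong and $\mathcal A_0\Phi=0$.

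In case (b) take $\Phi'\in N_\beta=N_{\beta'}$, where $\beta+\beta'>1$ and $\beta'<1$. Multiply (4.7), with $r=e^{1-L}$, by $\varepsilon^{\beta-1}$. By (4.2) and Lemma 4.1 every term is $O(\varepsilon^{\beta+\beta'-1})$, except for
$$-\sum_a\mu_a\langle\chi_r\Phi'_a,J_a\varepsilon^\beta\varphi_{n,a}\rangle.$$
Block $j$ contributes $O(e^{(1-\beta-\beta')j})$ to this sum. By dominated convergence $\mathfrak q_\mu(\Phi',\Phi)=0$. Since $\mu\notin\mathcal C$ we get $\Phi=0$.

*Part (ii).* The statement about $\eta_n$ follows from Lemma 4.1(iii) and (4.2). The sequence $\tilde\xi_n$ is bounded in $\mathcal W$; let $\xi$ be a weak limit.

Pair $\mathcal A_\varepsilon\varphi_n=g_n$ with $\nu$, evaluate at $\varepsilon q$ and multiply by $\varepsilon$. We examine the result in $L^2(|q|<r)$ for fixed $r$.

- By (2.1) and (2.2), $M_\varepsilon$ contributes $(\alpha-k_z)\tilde\xi_n+o(1)$.
- The blocks of $X_\varepsilon$ with $L-l\le I$ converge in norm to those of $K_z$, and their action on $\eta_n$ tends to $0$. The remaining blocks contribute $O(e^{-(1-\beta)I})$.
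- The right side is $\int\langle\nu_a,w_a(\varepsilon p_a)\rangle\hat f_n(|P|^2-z)^{-1}dp_a=(G_{\bar z}^*f_n)_a+o(1)$.

Hence $T_z^\alpha\tilde\xi_n-G_{\bar z}^*f_n\to0$ in $L^2_{\rm loc}$. Local compactness of $K_z$ gives the stated convergence and the equation for $\xi$. By Lemma 3.6(i), $\xi$ has an asymptotic part $\zeta\in E^\beta$.

*Claim: $\zeta\in\Lambda$.* The space $\Lambda$ is the sum of the limits of the spaces $D_\varepsilon\Lambda_\sigma$. As $\Lambda$ is Lagrangian, it suffices to prove that $\omega(\zeta',\zeta)=0$ whenever $\zeta'=\lim D_\varepsilon\zeta_n$ with $\zeta_n\in\Lambda_\sigma$ and $|\sigma|<\beta$.

We have $\|\zeta_n\|\lesssim\varepsilon^{-\sigma}L^m$ for some $m$. So there are solutions $\Phi_n\in N_{\sigma_-}$ with
$$|\Phi_n-(1-\chi_1)\zeta_n\nu|_j\lesssim L^me^{-\gamma j}e^{\sigma(L-j)},\qquad\gamma=\sigma_+-\sigma.$$
This remainder tends to $0$ when $L-j$ is fixed. Moreover $|\Phi_n|_j\lesssim e^{\beta|L-j|}$ for all $j\ge0$, since one of $j$ and $L-j$ is at least $L/2$.

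Apply (4.7) with $\Phi'=\Phi_n$ at the radius $\varepsilon r$, where $r$ is large. By (4.2) the left side is $O(r^{\beta-1})$. By Lemma 4.1(ii) the middle term is $O(r^{2\beta-2}+|\mu|r^{2\beta-1})$. Both bounds are uniform in $n$. The last term tends to $\omega_r(\zeta',\xi)$, by rescaling, (2.1), Lemma 4.1(i) and dominated convergence over the blocks.

Now let $r\to\infty$. Since $\mu=0$ or $\beta<\frac12$, (3.2) gives $\omega(\zeta',\zeta)=0$. This proves the claim.

*Part (iii).* In the first formula of (4.1), block $j$ contributes a function of norm $\lesssim\varepsilon e^j|\varphi_n|_j\lesssim e^{-(1-\beta)(L-j)}$. On blocks with $L-j$ bounded we may drop $\eta_n$, and replace $\langle w_a(\varepsilon p_a),\nu_a\rangle$ by $c_0$, with error $o(1)$. Hence
$$\psi_n-R_0(z)f_n+G_z\tilde\xi_n\to0.$$
Since $G_z\chi_r:\mathcal W\to L^2$ has norm $O(r^{\beta-1})$, part (ii) finishes the proof. ∎

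*Proof of Theorem 4.6.* In case (a) let $\mathcal K\subseteq\operatorname{Ker}H$ be the finite dimensional space given by Proposition 4.4. In case (b) put $\mathcal K=0$. Let $\mathcal K_\varepsilon=\{\Psi(\cdot/\varepsilon):\Psi\in\mathcal K\}$. For the moment let $\Pi_\varepsilon$ denote the projection onto $\mathcal K_\varepsilon$. The Fourier transforms of unit vectors in $\mathcal K_\varepsilon$ concentrate at infinity. So $\Pi_\varepsilon\to0$ strongly, and
$$\|G_{\bar z}^*\Pi_\varepsilon\|+\|S_z\Pi_\varepsilon\|+\|\Pi_\varepsilon S_z\|\to0\tag{4.8}$$
for the operator norms on $L^2$.

*Claim: for large $n$, every solution of $(H_\varepsilon-z)\psi=f$ satisfies*
$$\min_{\psi^0\in\mathcal K_\varepsilon}\bigl(\varepsilon^\beta\|\varphi(\psi-\psi^0)\|_\beta+\|\psi^0\|\bigr)\lesssim\|f\|.$$
Otherwise, along a subsequence, there are $\psi_n$ for which the minimum is $1$ while $f_n\to0$. Let $\psi_n^0$ be minimisers. Apply Lemma 4.7 to $\psi_n-\psi_n^0$, for which the right side is $f_n+z\psi_n^0$. This tends weakly to $0$, so $\xi=0$ by Lemma 3.6(ii).

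By (4.8) the amplitudes tend to $0$ in $|\cdot|_{L-i}$ for each $i$, and $\psi_n-\psi_n^0\to0$. Self-adjointness of $H_\varepsilon$ gives $\psi_n\to0$, so $\psi_n^0\to0$.

In case (a), add to $\psi_n^0$ the element of $\mathcal K_\varepsilon$ with amplitude $\varepsilon^{-\beta}\Phi$. Its $L^2$ norm is $O(\varepsilon^{1-\beta})$, and its amplitude has size $O(\varepsilon^{-\beta}e^{-j})$ for $0\le j\le L$. In case (b) we have $\Phi=0$ and make no change.

In both cases we still have $\psi_n^0\to0$. The sequence $\varepsilon^\beta e^{\beta j}|\varphi(\psi_n-\psi_n^0)|_j$ is bounded in $\ell^2$, and now tends to $0$ when either $j$ or $L-j$ is fixed. Hence $\varepsilon^\beta\|\rho\,\varphi(\psi_n-\psi_n^0)\|_\beta\to0$. By (4.2) and (4.4) the same holds without $\rho$. This contradicts the normalisation and proves the claim.

Now let $f_n\to f$ weakly, and put $\psi_n=(H_\varepsilon-z)^{-1}f_n$. The claim allows us to apply Lemma 4.7 to $\psi_n-\psi_n^0$, with $\psi_n^0\in\mathcal K_\varepsilon$ bounded. In particular (3.3) has a solution, which is unique by Lemma 3.6(ii). So $H^{\alpha,\Lambda}-z$ has an everywhere defined inverse $R(z)$. Put
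$$C_n=(H_\varepsilon-z)^{-1}(1-\Pi_\varepsilon)-S_z,\qquad C=R(z)-S_z.$$
Lemma 4.7(iii), (4.8) and uniqueness of the limit show that $C_nf_n\to Cf$ whenever $f_n\to f$ weakly. The same holds along any subsequence.

In particular $C_n\to C$ strongly. If $f_m\to0$ weakly, choose increasing $n_m$ with $(C_{n_m}-C)f_m\to0$; then $Cf_m\to0$. So $C$ is compact. For any weakly convergent sequence it follows that $(C_n-C)f_n\to0$, and hence $\|C_n-C\|\to0$. Passing to the limit gives $R(z)^*=R(\bar z)$, so $H^{\alpha,\Lambda}$ is self-adjoint.

It remains to check that $\mathcal K=\operatorname{Ker}H$ in case (a). If not, take a non-zero element of $\operatorname{Ker}H$ orthogonal to $\mathcal K$, and let $f_n\in\operatorname{Ker}H_\varepsilon$ be its normalised dilates. Then $f_n\to0$ weakly and $S_zf_n\to0$. So $-f_n/z=(C_n+S_z)f_n\to0$, which is absurd. ∎

### 4.4 The set of limits

**Theorem 4.8.** *Under the hypotheses of Theorem 4.6, the limit points of $D_\varepsilon\Lambda^\beta$ as $\varepsilon\to0$ form a torus of positive dimension, on which the dilations act as a linear flow with dense orbits. Different points $\Lambda$ of this torus give different operators $H^{\alpha,\Lambda}$. In particular $H_\varepsilon$ has no strong resolvent limit as $\varepsilon\to0$.*

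*Proof.* On $E^\beta$ use the Jordan decomposition to write $D_\varepsilon=\varepsilon^{\mathsf R}\varepsilon^{\mathsf I}\varepsilon^{\mathsf N}$ with commuting factors. Here $\mathsf R$ and $\mathsf I$ act on $E(s)$ as $\operatorname{Re}s$ and $i\operatorname{Im}s$, and $\mathsf N$ is nilpotent.

The first factor preserves $\Lambda^\beta$. The Plücker coordinates of $\varepsilon^{\mathsf N}\Lambda^\beta$ are polynomials in $\log\varepsilon$, so this subspace has a limit $\Lambda^\infty$. The limit points of $\varepsilon^{\mathsf I}$ form the closure $\mathbb T$ of that one-parameter group, which is a torus. So the set in question is the orbit $\mathbb T\Lambda^\infty$.

Suppose this orbit is a single point. Then the Lagrangian subspace $\Lambda^\infty$ is invariant under $\mathsf R$ and $\mathsf I$, so it is the sum of its intersections with the spaces $E(s)$. Take $i\tau$ as in Proposition 3.2(ii). By Lemma 3.4, $\Lambda^\infty\cap E(i\tau)=0$, and $E(i\tau)$ is $\omega$-orthogonal to every other $E(s)$. Thus $E(i\tau)$ is $\omega$-orthogonal to $\Lambda^\infty$, and so contained in it. This is a contradiction.

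Finally let $\Lambda$ be a limit point. The range of $T_z^\alpha:\mathcal D(\Lambda)\to\mathcal W'$ is closed, and by Theorem 4.6 it contains the dense range of $G_{\bar z}^*$. So this map is an isomorphism, and the charges of functions in the domain of $H^{\alpha,\Lambda}$ are dense in $\mathcal D(\Lambda)$. Their asymptotic parts therefore fill $\Lambda$, and the operator determines $\Lambda$. ∎

*Proof of Theorems 1.2 and 1.3.* By Proposition 3.2(iii) equal masses are not exceptional and $\Gamma=\{0\}$. By Lemma 4.5 either $\mu=0$ or $\mu\notin\mathcal C$. So Theorems 4.6 and 4.8 apply with $\beta=\frac14$.

The space $E^\beta$ is spanned by $\zeta_\pm=|q|^{-2\pm is_0}(1,1,1)$. These are $\omega$-orthogonal, and $\omega(\zeta_+,\zeta_+)=-\omega(\zeta_-,\zeta_-)\ne0$. Hence the Lagrangian subspaces are the lines spanned by
$$|q|^{-2}\sin(s_0\log|q|+\theta)\,(1,1,1),\qquad\theta\in\mathbb R/\pi\mathbb Z.$$
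The dilation $D_\varepsilon$ adds $s_0\log\varepsilon$ to $\theta$. Both theorems follow on taking $\theta_V$ to be the phase of $\Lambda^\beta$.

If $V$ is even then $H_\varepsilon$, and hence each limit, commutes with permutations of the particles. Symmetrising a function does not change the asymptotic part of its charge, so the limits remain distinct on the bosonic subspace. ∎

## References

[AGHH] S. Albeverio, F. Gesztesy, R. Høegh-Krohn and H. Holden, *Solvable Models in Quantum Mechanics*, Springer, 1988.

[AHW] S. Albeverio, R. Høegh-Krohn and T. T. Wu, A class of exactly solvable three-body quantum mechanical problems and the universal low energy behavior, *Phys. Lett. A* 83 (1981).

[BCFT1] G. Basti, C. Cacciapuoti, D. Finco and A. Teta, The three-body problem in dimension one: from short-range to contact interactions, arXiv:1803.08358.

[BCFT2] G. Basti, C. Cacciapuoti, D. Finco and A. Teta, Three-body Hamiltonian with regularized zero-range interactions in dimension three, arXiv:2107.07188.

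[BH] E. Braaten and H.-W. Hammer, Universality in few-body systems with large scattering length, *Phys. Rep.* 428 (2006).

[BHK] P. F. Bedaque, H.-W. Hammer and U. van Kolck, Renormalization of the three-body system with short-range interactions, *Phys. Rev. Lett.* 82 (1999).

[Da] G. S. Danilov, On the three-body problem with short-range forces, *Soviet Phys. JETP* 13 (1961).

[De] G. Dell'Antonio, Zero range interactions in d=3 and d=2 revisited, arXiv:1806.08691.

[Ef] V. Efimov, Weakly-bound states of three resonantly-interacting particles, *Soviet J. Nucl. Phys.* 12 (1971).

[El] D. M. Elton, Fredholm properties of elliptic operators on $\mathbb R^n$, arXiv preprint, December 2000.

[GH] M. Griesemer and M. Hofacker, From short-range to contact interactions in two-dimensional many-body quantum systems, *Ann. Henri Poincaré* 23 (2022).

[GHL] M. Griesemer, M. Hofacker and U. Linden, From short-range to contact interactions in the 1d Bose gas, *Math. Phys. Anal. Geom.* 23 (2020).

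[Ko] V. A. Kondrat'ev, Boundary value problems for elliptic equations in domains with conical or angular points, *Trudy Moskov. Mat. Obshch.* 16 (1967).

[LM] R. B. Lockhart and R. C. McOwen, Elliptic differential operators on noncompact manifolds, *Ann. Scuola Norm. Sup. Pisa* 12 (1985).

[MF] R. A. Minlos and L. D. Faddeev, On the point interaction for a three-particle system in quantum mechanics, *Soviet Phys. Dokl.* 6 (1962).

[Mi] A. Michelangeli, Models of zero-range interaction for the bosonic trimer at unitarity, arXiv:2006.02426.

[So] A. V. Sobolev, The Efimov effect. Discrete spectrum asymptotics, *Comm. Math. Phys.* 156 (1993).

[ST] G. V. Skornyakov and K. A. Ter-Martirosyan, Three body problem for short range forces. I, *Soviet Phys. JETP* 4 (1957).

[Y] D. R. Yafaev, On the theory of the discrete spectrum of the three-particle Schrödinger operator, *Mat. Sb.* 94 (1974).
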